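\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[vmargin=3.2cm,hmargin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{openproblem}{Open Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Bl}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tN}{\smash{\widetilde{\mathcal{N}}}}
\newcommand{\Max}{\mathsf{M}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\defeq}{\coloneqq}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
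\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\floor}{\lfloor}{\rfloor}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}

\title{Extension of traces of Sobolev mappings into noncompact targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a complete metric space $\mathcal E$, $m \ge 1$ and $1<p<\infty$, Gagliardo's trace theorem is shown to hold for $W^{1,p}$ mappings from all compact $(m+1)$-dimensional manifolds with boundary into $\mathcal E$ if and only if $\mathcal E$ is Lipschitz $\min\{m,\lfloor p-1\rfloor\}$-connected. For a compact target manifold $\mathcal N$ and $2 \le p<3 \le m+1$, the traces on the sphere $\mathbb S^m$ are the mappings with a fractional Sobolev lifting to the universal covering if and only if the Dehn function of $\pi_1(\mathcal N)$ is at most quadratic. When $p>m+1$, traces with values in an arbitrary compact manifold are extended to a collar with an optimal nonlinear estimate.
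\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a compact connected Riemannian manifold $\cW$ of dimension $m+1\ge2$ with nonempty boundary and given $p\in(1,\infty)$, Gagliardo's theorem \cite{Gagliardo} identifies the boundary values of the functions in $W^{1,p}(\cW,\R)$ with the functions in $W^{1-1/p,p}(\partial\cW,\R)$.

This statement makes sense for mappings into any complete metric space $\cE$. All our mappings are measurable and have essentially separable range. Following Reshetnyak \cite{Reshetnyak} (see also \cite{HKST}), a mapping $U:\cW\to\cE$ belongs to $W^{1,p}(\cW,\cE)$ when there is $g\in L^p(\cW)$ such that, for every $1$-Lipschitz function $\varphi:\cE\to\R$, one has $\varphi\circ U\in W^{1,p}(\cW,\R)$ and $\abs{D(\varphi\circ U)}\le g$. The least such $g$ is denoted by $\abs{DU}$. The mapping $U$ has \emph{trace} $u$ when each $\varphi\circ U$ has trace $\varphi\circ u$. The space $W^{1-1/p,p}(\partial\cW,\cE)$ is defined by the finiteness of the energy
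\[
 E_p(u)\defeq\iint_{\partial\cW\times\partial\cW}\frac{d_\cE(u(y),u(x))^p}{d_\cW(y,x)^{m+p-1}}\dif y\dif x .
\]
We say that $\cE$ has the \emph{$p$-extension property on $\cW$} if there is a constant $C$ such that every $u\in W^{1-1/p,p}(\partial\cW,\cE)$ is the trace of some $U\in W^{1,p}(\cW,\cE)$ with
\begin{equation}\label{eq_linear}
 \int_\cW\abs{DU}^p\le C\,E_p(u).
\end{equation}

\medskip

When the target is a \emph{compact} connected Riemannian manifold $\cN$ without boundary, the problem is governed by homotopy groups. Hardt \& Lin \cite[th.\ 6.2]{HardtLin} proved the $p$-extension property when $\pi_1(\cN),\dotsc,\pi_{\floor{p-1}}(\cN)$ are trivial. Obstructions were found in \cite{HardtLin,BethuelDemengel,Bethuel,MVS}, and Van Schaftingen \cite{VS_traces} showed that there are no others. In particular, on a half-space of dimension larger than $p$, all traces extend if and only if $\pi_1(\cN),\dotsc,\pi_{\floor{p-2}}(\cN)$ are finite and $\pi_{\floor{p-1}}(\cN)$ is trivial.

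\emph{Noncompact} targets appear as soon as $\pi_1(\cN)$ is infinite. If $p\ge2$ and $\cW$ is simply-connected, every mapping in $W^{1,p}(\cW,\cN)$ can be lifted with the same energy over the universal covering $\pi:\tN\to\cN$ \cite[th.\ 1]{BethuelChiron}. Extending $u$ therefore means lifting $u$ and then extending its lifting. The first step is well understood thanks to \cite{VS_lifting}, where it is pointed out that the second one lies outside the scope of Hardt \& Lin's theorem, even when the relevant homotopy groups of $\tN$ vanish. For metric targets, the trace problem was studied by Chiron \cite{Chiron}.

Our main result determines all the complete metric spaces for which Hardt \& Lin's theorem holds. The space $\cE$ is \emph{Lipschitz $k$-connected} if there is a constant $C$ such that, for each $j\in\{0,\dotsc,k\}$, every $L$-Lipschitz mapping from $\Sp^j$ to $\cE$ has a $CL$-Lipschitz extension to the closed unit ball $\Bl^{j+1}$.

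\begin{theorem}\label{thm_main}
Let $\cE$ be a complete metric space, let $m\ge1$, let $p\in(1,\infty)$ and let $k\defeq\min\{m,\floor{p-1}\}$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\cE$ is Lipschitz $k$-connected.
\item[(ii)] $\cE$ has the $p$-extension property on every $\cW$ of dimension $m+1$.
\item[(iii)] For every $\cW$ of dimension $m+1$ there is a constant $C$ such that every $L$-Lipschitz mapping $u:\partial\cW\to\cE$ is the trace of some $U\in W^{1,p}(\cW,\cE)$ with $\norm{DU}_{L^p}\le CL$.
\item[(iv)] $\cE$ has the $q$-extension property on $\Bl^{m+1}$ for every $q\in(1,p]$.
\end{enumerate}
\end{theorem}

No local compactness, doubling or curvature assumption is made on $\cE$. Property (ii) thus depends on $p$ only through its integer part, and if it holds for $p=m+1$, it holds for every $p$. Banach spaces and complete $\mathrm{CAT}(0)$ spaces satisfy it for all $m$ and $p$. By \cite{BaloghFassler,WengerYoung}, the sub-Riemannian Heisenberg group of topological dimension $2n+1$ satisfies it exactly when $m<n$ or $p<n+1$.

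Lipschitz connectivity is the classical condition for extending Lipschitz mappings \cite{Almgren,LangSchlichenmaier}. Zimmerman \cite{Zimmerman} used it to construct Sobolev extensions of Lipschitz data, which corresponds to the implication from (i) to (iii). Our proof that (i) implies (ii) combines the Whitney-type construction of these works with an averaging of singular projections as in \cite{HardtLin}. The main point of Theorem~\ref{thm_main} is the converse, which rests on the following result at the conformal exponent.

\begin{theorem}\label{thm_filling}
Let $n\ge2$ and let $\cE$ be a complete Lipschitz $(n-2)$-connected metric space. If there is a constant $K$ such that every $L$-Lipschitz mapping $f:\Sp^{n-1}\to\cE$ is the trace of some $U\in W^{1,n}(\Bl^n,\cE)$ with $\norm{DU}_{L^n}\le KL$, then $\cE$ is Lipschitz $(n-1)$-connected.
\end{theorem}

The exponent $n$ cannot be lowered, since $f(x/\abs x)$ belongs to $W^{1,q}$ for all $q<n$. The closest earlier result is due to Lytchak, Wenger \& Young \cite{LWY}. They showed that, in a locally compact geodesic space with a quadratic isoperimetric inequality, closed curves have H\"older fillings of every exponent less than $1$, and they left the exponent $1$ open.

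To prove Theorem~\ref{thm_filling}, we replace a Sobolev filling by a Lipschitz mapping on a ball with holes, fill the holes in the same way, and iterate. To keep the Lipschitz constants from multiplying, holes of all sizes have to be enlarged at once by a single Lipschitz change of variable (Proposition~\ref{prop_balls}). This question is akin to Guth's problem on expanding embeddings \cite{Guth}. We give each hole the volume it needs by optimal transport, we separate the holes by a random choice, and we restore their shape by an implicit perturbation that exploits the monotonicity of the transport.

When $p<m+1$, the estimate \eqref{eq_linear} need not be assumed.

\begin{theorem}\label{thm_onto}
Let $2\le p<m+1$ and let $\cE$ be a complete length space which is Lipschitz $\floor{p-2}$-connected. Every mapping in $W^{1-1/p,p}(\Sp^m,\cE)$ is the trace of a mapping in $W^{1,p}(\Bl^{m+1},\cE)$ if and only if $\cE$ is Lipschitz $\floor{p-1}$-connected.
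\end{theorem}

For $p<3$, every complete length space satisfies the assumption. Taking $\cE=\tN$, we can decide when the lifting problem and the extension problem are equivalent.

\begin{theorem}\label{thm_dehn}
Let $m\ge2$, let $2\le p<3$ and let $\pi:\tN\to\cN$ be the universal covering of a compact Riemannian manifold. The set of traces of the mappings in $W^{1,p}(\Bl^{m+1},\cN)$ coincides with
\[
 \bigl\{\pi\circ\widetilde u\bigm|\widetilde u\in W^{1-1/p,p}(\Sp^m,\tN)\bigr\}
\]
if and only if the Dehn function of $\pi_1(\cN)$ is at most quadratic.
\end{theorem}

This description of traces is asserted for every $\cN$, without a detailed proof, in the introduction of \cite{MVS}. By Theorem~\ref{thm_dehn} it is correct when $\pi_1(\cN)$ is abelian, hyperbolic or automatic. It fails for the three-dimensional Heisenberg nilmanifold, whose fundamental group has a cubic Dehn function \cite{Epstein}, although its universal covering is contractible.

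\medskip

Our second aim concerns \emph{nonlinear estimates} for compact targets. Let $\cM$ be a compact connected $m$-dimensional Riemannian manifold without boundary, and define $E_p$ on $\cM$ as above. When $p\ge m+1$, every $u\in W^{1-1/p,p}(\cM,\cN)$ is the trace on $\cM\times\{0\}$ of some $U\in W^{1,p}(\cM\times(0,1),\cN)$ \cite{BethuelDemengel}, but in general there is no linear estimate \cite{MVS}. Van Schaftingen \cite[Open Problem 3]{VS_lifting} asked whether one can achieve
\begin{equation}\label{eq_nonlinear}
 \int_{\cM\times(0,1)}\abs{DU}^p\le C\Bigl(E_p(u)+E_p(u)^{\frac p{p-1}}\Bigr).
\end{equation}
For $\cN=\Sp^1$ and $p>2$, this comes from the lifting estimates of Merlet \cite{Merlet} and Mironescu \& Molnar \cite{MironescuMolnar}.

\begin{theorem}\label{thm_nonlinear}
Let $\cM$ and $\cN$ be as above. If $p>m+1$, then there is a constant $C$ such that every $u\in W^{1-1/p,p}(\cM,\cN)$ has an extension $U\in W^{1,p}(\cM\times(0,1),\cN)$ satisfying \eqref{eq_nonlinear}.
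\end{theorem}

The mappings $u=e^{it\varphi}$, with $\varphi$ smooth and $t\to\infty$, show that the power $p/(p-1)$ is optimal. The universal covering is of no help for a general $\cN$. We replace it by the manifold $\cM$ itself, endowed with a conformal metric that depends on $u$, and we prove that this space is uniformly Lipschitz connected at small scales.

When $p=m+1$, the estimate is known to fail if $\pi_m(\cN)$ is nontrivial \cite{PetracheRiviere,MVS}, so the range of exponents in Theorem~\ref{thm_nonlinear} is optimal too. At this exponent the geometry of the covering matters again.

\begin{theorem}\label{thm_critical}
Let $m\ge2$ and $p=m+1$. Assume that $\cM$ is simply-connected and that $\tN$ is Lipschitz $(m-1)$-connected. The conclusion of Theorem~\ref{thm_nonlinear} holds if and only if $\tN$ is Lipschitz $m$-connected.
\end{theorem}

We do not know what replaces Theorems~\ref{thm_onto} and~\ref{thm_critical} without connectivity in the lower dimensions. The compact case shows that the answer has to allow for finite homotopy groups.

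\begin{openproblem}
Given $3\le p<m+1$, characterize the complete Riemannian manifolds that have the $p$-extension property on $\Bl^{m+1}$ for this single exponent.
\end{openproblem}

\medskip

The letters $C$ and $c$ denote positive constants that may change from line to line. We write $B_r\defeq B(0,r)$ for open balls, $\lambda B$ for the concentric dilate of a ball or a cube $B$, and $\Max$ for the uncentred maximal operator on $\R^n$. We use slicing, gluing along traces, Morrey's inequality and the inequality
\begin{equation}\label{eq_pointwise}
 d_\cE(U(y),U(x))\le C\abs{y-x}\bigl(\Max\abs{DU}(x)+\Max\abs{DU}(y)\bigr),
\end{equation}
valid at Lebesgue points. These follow from their scalar versions applied to countably many distance functions \cite{HKST}.

\section{Extension into Lipschitz connected spaces}\label{sec_sufficient}

In this section we prove the sufficiency part of Theorem~\ref{thm_main}.

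\begin{proposition}\label{prop_sufficient}
Let $k\in\{0,\dotsc,m\}$, let $p \in (1,\infty)$ and let $\cE$ be complete and Lipschitz $k$-connected. If $p<k+2$ or $k=m$, then $\cE$ has the $p$-extension property on every $\cW$ of dimension $m+1$.
\end{proposition}

\subsection{Mappings into a skeleton of the nerve}\label{sec_nerve}

Set $\delta(x)\defeq\dist(x,\partial\cW)$. We fix a Whitney partition of unity $(\varphi_i)_{i\in I}$ of the interior of $\cW$. Each $\varphi_i$ is supported in a ball $B(x_i,\delta(x_i)/5)$, each of these balls meets a bounded number of the others, and $\abs{D\varphi_i}\le C/\delta(x_i)$.

Let $I(x)\defeq\{i\mid x\in\supp\varphi_i\}$ and let $\sigma(x)\subset\ell^2(I)$ be the simplex spanned by the basis vectors $e_i$ with $i\in I(x)$. Note that $\sigma(x')\subseteq\sigma(x)$ for $x'$ close to $x$. These simplices and their faces form a complex $\cK$ of bounded dimension, whose $j$-skeleton is denoted by $\cK^j$.

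\begin{lemma}\label{lem_nerve}
\textup{(a)} If $p<k+2$, then for every nonnegative $h\in L^1(\cW)$ there is a mapping $\psi$ with $\psi(x)\in\sigma(x)\cap\cK^{k+1}$ and
\[
 \int_\cW(\delta\abs{D\psi})^p\,h\le C\int_\cW h .
\]
It is defined and locally Lipschitz in the interior of $\cW$ outside a relatively closed set which, in each chart of a fixed atlas, is avoided by almost every line parallel to an axis.

\textup{(b)} If $k=m$, then there is a locally Lipschitz mapping $\psi$ on the interior of $\cW$ with $\psi(x)\in\sigma(x)\cap\cK^{k+1}$ and $\delta\abs{D\psi}\le C$.
\end{lemma}

\begin{proof}
Let $(\omega_i)_{i\in I}$ be independent and uniformly distributed in $[1,2]$, and let $t_i\defeq\omega_i\varphi_i$. Let $\tau(x)$ be the $(k+3)$-th largest of the numbers $t_i(x)$, and let $\gamma\defeq\max_it_i-\tau$. Where $\gamma>0$, we define
\[
 \psi\defeq\frac{\sum_i(t_i-\tau)_+\,e_i}{\sum_i(t_i-\tau)_+}.
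\]
At most $k+2$ coordinates are nonzero, so $\psi(x)\in\sigma(x)\cap\cK^{k+1}$. We also have $\abs{D\gamma}\le C/\delta$ and $\abs{D\psi}\le C/(\gamma\delta)$.

Since $\max_it_i\ge c$, the inequality $\gamma(x)\le\varepsilon\le c/2$ requires $k+3$ indices with $\varphi_i(x)\ge c/4$ whose values $t_i(x)$ lie within $\varepsilon$ of each other. Hence
\begin{equation}\label{eq_gap}
 \mathbb P\bigl(\gamma(x)\le\varepsilon\bigr)\le C\varepsilon^{k+2}.
\end{equation}
Applying \eqref{eq_gap} on an $\varepsilon$-net of a compact segment and letting $\varepsilon\to0$, we see that $\gamma$ almost surely does not vanish on that segment. By Fubini's theorem, almost surely the set $\{\gamma=0\}$ is avoided by almost every coordinate line. If $p<k+2$, then \eqref{eq_gap} also gives $\mathbb E\,\gamma(x)^{-p}\le C$, and (a) follows.

If $k=m$, we apply \eqref{eq_gap} on an $\varepsilon\delta(x_i)$-net of $\supp\varphi_i$. The event $\{\min_{\supp\varphi_i}\gamma<\varepsilon\}$ has probability at most $C\varepsilon^{m+2}\varepsilon^{-m-1}$, and it shares variables with a bounded number of the other such events. For a small fixed $\varepsilon$, the Lov\'asz local lemma \cite{AlonSpencer} shows that any finite family of these events can be avoided. By compactness of $[1,2]^I$ they can all be avoided, which proves (b).
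\end{proof}

Let now points $y_i\in\cE$ be given for $i\in I$. If $\cE$ is Lipschitz $k$-connected, we can set $G(e_i)\defeq y_i$ and extend $G$ successively to the simplices of dimension $1,\dotsc,k+1$. The skeleta of positive dimension of a simplex are quasiconvex, so the resulting mapping $G:\cK^{k+1}\to\cE$ satisfies
\begin{equation}\label{eq_G}
 \Lip\bigl(G|_{\sigma(x)\cap\cK^{k+1}}\bigr)\le C\Delta(x),\qquad\text{where }\Delta(x)\defeq\diam\{y_i\mid i\in I(x)\}.
\end{equation}

\subsection{Construction of the extension}

\begin{proof}[Proof of Proposition~\ref{prop_sufficient}]
Let $y_i\defeq u(z_i)$, where the points $z_i$ are independent and uniformly distributed in $\partial\cW\cap B(x_i,2\delta(x_i))$. With $S(x)\defeq\partial\cW\cap B(x,3\delta(x))$, we have
\[
 \mathbb E\,\Delta(x)^p\le\frac C{\delta(x)^{2m}}\iint_{S(x)\times S(x)}d_\cE(u(z'),u(z))^p\dif z'\dif z .
\]
If $z,z'\in S(x)$, then $d_\cW(z,z')/6\le\delta(x)\le d_\cW(x,z)\le3\delta(x)$. The integral of $\delta^{-2m-p}$ over such points $x$ is thus at most $Cd_\cW(z,z')^{1-m-p}$. Similarly, if $x=(\bar x,t)$ lies in a normal collar $\partial\cW\times(0,t_0)$, then
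\[
 \mathbb E\max_{i\in I(x)}d_\cE(y_i,u(\bar x))^p\le\frac C{t^m}\int_{\partial\cW\cap B(\bar x,4t)}d_\cE(u(z),u(\bar x))^p\dif z .
\]
By Fubini's theorem, the points $z_i$ can be fixed so that
\begin{equation}\label{eq_vertices}
 \int_\cW\frac{\Delta^p}{\delta^p}+\int_{\partial\cW\times(0,t_0)}\max_{i\in I(x)}\frac{d_\cE(y_i,u(\bar x))^p}{t^p}\dif x\le CE_p(u).
\end{equation}

We take $\psi$ from Lemma~\ref{lem_nerve}, with $h=(\Delta/\delta)^p$ in case (a), and we set $U\defeq G\circ\psi$. For every $1$-Lipschitz function $\varphi$, the function $\varphi\circ U$ is locally bounded and is locally Lipschitz on almost every coordinate line. By \eqref{eq_G}, $\abs{D(\varphi\circ U)}\le C\Delta\abs{D\psi}$. Hence $U\in W^{1,p}(\cW,\cE)$ and \eqref{eq_linear} holds. Finally, \eqref{eq_G} and \eqref{eq_vertices} show that $d_\cE(U(x),u(\bar x))/t$ is $p$-integrable on the collar, so the trace of $U$ is $u$.
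\end{proof}

\section{Simultaneous enlargement of balls}

This section is purely Euclidean. Its outcome is the following change of variable, whose Lipschitz constant does not depend on the number of balls, on their sizes, or on the factors by which they are enlarged.

\begin{proposition}\label{prop_balls}
For every $n\ge1$ there are constants $\kappa\in(0,1/2)$ and $C$ with the following property. Let $\delta:\R^n\to[0,\infty)$ be $1$-Lipschitz. Let $A_i=B(a_i,\ell_i)$ be at most countably many balls such that the balls $3A_i$ are pairwise disjoint and contained in $B_{3/4}$, and set $\delta_i\defeq\delta(a_i)$. If
\begin{equation}\label{eq_small}
 \ell_i\le\kappa\delta_i\quad\text{for each $i$}\qquad\text{and}\qquad\sum_i\delta_i^n\le\kappa^n,
\end{equation}
then there is a $C$-Lipschitz mapping $\Theta:\Bl^n\to\Bl^n$, equal to the identity on $\Sp^{n-1}$, such that each $R_i\defeq\Theta^{-1}(A_i)$ is an open ball of radius $\kappa\delta_i$ and $\Theta:R_i\to A_i$ is a surjective homothety.
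\end{proposition}

In the three lemmas below, the assumptions are those of Proposition~\ref{prop_balls}, the family is finite, and $\kappa$ is small enough in terms of $n$. We use repeatedly that a smooth mapping of $\R^n$ with invertible derivative, equal to the identity outside a compact set, is a covering and hence a diffeomorphism.

\subsection{Creating volume}

\begin{lemma}\label{lem_transport}
There is a diffeomorphism $T$ of $\R^n$, equal to the identity outside $B_1$, such that $\abs{T-\id}\le C\kappa$, such that $DT\xi\cdot\xi\ge\abs\xi^2/2$ for all $\xi\in\R^n$, and such that $\abs{T(\frac12A_i)}\ge\delta_i^n/2$ for each $i$.
\end{lemma}

\begin{proof}
Let $B^*$ be the ball centred at $0$ of volume $\sum_i\delta_i^n$. By Brenier's theorem \cite{Brenier}, there is a convex function $\phi^*$ on $B^*$ whose gradient equals $a_i$ on a set $D_i$ of measure $\delta_i^n$, for each $i$. The convex function
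\[
 \phi_0(x)\defeq\sup_{y\in B^*}\bigl(x\cdot y-\phi^*(y)\bigr)
\]
is $C\kappa$-Lipschitz, and its subdifferential $\partial\phi_0(a_i)$ is a convex set containing $D_i$. Choose a compact set $D_i'$ in the interior of $\partial\phi_0(a_i)$ with $\abs{D_i'}\ge\delta_i^n/2$. For some $\varepsilon>0$ and all $y\in D_i'$,
\[
 \phi_0(x)-x\cdot y\ge\phi_0(a_i)-a_i\cdot y+\varepsilon\abs{x-a_i}.
\]
If $\phi$ is a sufficiently fine mollification of $\phi_0$, then $\phi(x)-x\cdot y$ has a local minimum in $\frac12A_i$ for each $y\in D_i'$. Thus $D_i'\subseteq\nabla\phi(\frac12A_i)$, and by convexity
\[
 \int_{\frac12A_i}\det(I+D^2\phi)\ge\int_{\frac12A_i}\det D^2\phi\ge\frac{\delta_i^n}2 .
\]
We set $T\defeq\id+\chi\nabla\phi$, where $\chi\in C^\infty_c(B_1,[0,1])$ is fixed and equals $1$ on $B_{3/4}$. Then $DT\xi\cdot\xi\ge(1-C\kappa)\abs\xi^2$, and the conclusion follows.
\end{proof}

\subsection{Separating the centres}

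The sets $T(\frac12A_i)$ may be very thin. They nevertheless contain points that are far apart. The proof uses the inductive counting form of the local lemma, as in \cite{WanlessWood}.

\begin{lemma}\label{lem_separation}
There are points $X_i\in T(\frac12A_i)$ such that the balls $B(X_i,2\kappa\delta_i)$ are pairwise disjoint and contained in $B_1$.
\end{lemma}

\begin{proof}
The inclusion in $B_1$ is automatic, since $\abs{X_i}\le3/4+C\kappa$. Choose the points $X_i$ independently and uniformly in the disjoint sets $T(\frac12A_i)$. Say that $i\ne j$ are in conflict if $\abs{X_i-X_j}<2\kappa(\delta_i+\delta_j)$. Since $T^{-1}$ is $2$-Lipschitz, a conflict implies
\[
 \abs{\delta_i-\delta_j}\le\abs{a_i-a_j}\le5\kappa(\delta_i+\delta_j),
\]
and hence $\delta_i/2\le\delta_j\le2\delta_i$. Conditioning on $X_i$, we find that the probabilities $p_{ij}$ of conflict satisfy
\[
 \sum_{j\ne i}p_{ij}\le\sup_{X\in\R^n}\frac{2^{n+1}}{\delta_i^n}\sum_j\abs[\big]{T(\tfrac12A_j)\cap B(X,6\kappa\delta_i)}\le C\kappa^n\le\frac14 .
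\]
Let $z(S)$ be the probability that there is no conflict within the set of indices $S$. We claim that $z(S)\ge z(S\setminus\{i\})/2$ for $i\in S$. Indeed, by independence and by induction on the size of $S$,
\[
 z(S)\ge z(S\setminus\{i\})-\sum_{j\in S\setminus\{i\}}p_{ij}\,z(S\setminus\{i,j\})\ge\Bigl(1-2\sum_{j\ne i}p_{ij}\Bigr)z(S\setminus\{i\}).
\]
There is thus no conflict at all with positive probability.
\end{proof}

\subsection{Restoring the shape}

We set $F\defeq T^{-1}$ and $x_i\defeq F(X_i)\in\frac12A_i$. We have $\abs{DF}\le2$ and $DF\xi\cdot\xi>0$ for $\xi\ne0$, but there is no uniform lower bound on $DF$. For this reason the next perturbation is cut off in the target rather than in the domain.

\begin{lemma}\label{lem_shape}
There are a constant $\theta\in(0,1/10)$, depending only on $n$, and a diffeomorphism $H$ of $\R^n$, equal to the identity outside $B_1$, such that $\abs{DH}\le C$ and $H(X_i+Z)=x_i+Z$ whenever $\abs Z\le\theta\ell_i$.
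\end{lemma}

\begin{proof}
Take $\eta_i\in C^\infty_c(B(x_i,\ell_i/2),[0,1])$ with $\eta_i=1$ on $B(x_i,\ell_i/4)$ and $\abs{\nabla\eta_i}\le8/\ell_i$. These functions have disjoint supports. Define
\[
 \beta_i(X_i+Z)\defeq\frac{Z}{16\sqrt{1+\abs Z^2/\ell_i^2}} .
\]
Then $\abs{\beta_i}\le\ell_i/16$, and $D\beta_i$ is symmetric positive definite with norm at most $1/16$. For each $X\in\R^n$, the right-hand side of
\[
 x=F(X)+\sum_i\eta_i(x)\beta_i(X)
\]
is a $\frac12$-Lipschitz function of $x$. The equation therefore has a unique solution $x=H_0(X)$. It depends smoothly on $X$, equals $X$ outside $B_1$, and satisfies
\[
 \Bigl(I-\sum_i\beta_i(X)\otimes\nabla\eta_i(x)\Bigr)DH_0(X)=DF(X)+\sum_i\eta_i(x)D\beta_i(X).
\]
The right-hand side has a positive definite symmetric part. Hence $DH_0$ is invertible and $\abs{DH_0}\le5$.

On $B(X_i,\ell_i/10)$ the mapping $F+\beta_i$ takes its values in $B(x_i,\ell_i/4)$, and thus coincides with $H_0$. On this ball we therefore have $DH_0\xi\cdot\xi\ge\abs\xi^2/20$ and $\abs{x_i+Z-H_0(X_i+Z)}\le4\abs Z$. For $\theta$ small there is a logarithmic cut-off $\zeta\in C^\infty_c(B_{1/10},[0,1])$ with $\zeta=1$ on $B_\theta$ and $\abs z\abs{\nabla\zeta(z)}\le1/100$. We set
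\[
 H(X_i+Z)\defeq\bigl(1-\zeta(Z/\ell_i)\bigr)H_0(X_i+Z)+\zeta(Z/\ell_i)(x_i+Z)
\]
on the disjoint balls $B(X_i,\ell_i/10)$, and $H\defeq H_0$ elsewhere. On these balls $DH\xi\cdot\xi\ge(\frac1{20}-\frac4{100})\abs\xi^2$, so $H$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_balls}]
Assume first that the family is finite. Let $\Upsilon$ be a $2$-Lipschitz homeomorphism which is radial in each ball $B(X_i,2\kappa\delta_i)$, is the identity elsewhere, and maps $R_i\defeq B(X_i,\kappa\delta_i)$ homothetically onto $B(X_i,\theta\ell_i)$. Let $\Gamma$ be a $C$-Lipschitz homeomorphism which is the identity outside $\bigcup_i3A_i$ and maps $B(x_i,\theta\ell_i)$ homothetically onto $A_i$. Then $\Theta\defeq\Gamma\circ H\circ\Upsilon$ has the required properties.

For an infinite family, let $\Theta_N$ be the mapping obtained for the first $N$ balls. Along a subsequence, $\Theta_N$ converges uniformly to some $\Theta$ and, for each $i$, the balls $\Theta_N^{-1}(A_i)$ converge to a ball $R_i$, which $\Theta$ maps homothetically onto $A_i$. If $\Theta(X)\in A_i$, then $\Theta_N(X)$ eventually stays in a compact subset of $A_i$, and hence $X\in R_i$.
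\end{proof}

\section{From Sobolev fillings to Lipschitz fillings}

We prove Theorem~\ref{thm_filling} in the following more detailed form. We pass freely between $\Bl^n$ and the cube $Q\defeq[-1,1]^n$ by a bi-Lipschitz homeomorphism.

\begin{proposition}\label{prop_filling}
Let $n\ge2$ and let $\cE$ be complete and Lipschitz $(n-2)$-connected. Consider the following statements, each of which is required for all $L>0$ and all $L$-Lipschitz mappings $f:\partial Q\to\cE$, with constants $K$ and $q>n$ independent of $f$ and $L$.
\begin{enumerate}
\item[(a)] $f$ is the trace of some $U\in W^{1,n}(Q,\cE)$ with $\norm{DU}_{L^n}\le KL$.
\item[(b)] There are $\lambda\in[1,K]$ and pairwise disjoint open cubes $Q_i\subset Q$ with $\lambda^n\sum_i\abs{Q_i}\le\abs Q/2$ such that $f$ has a $KL$-Lipschitz extension to $Q\setminus\bigcup_iQ_i$ which is $\lambda L$-Lipschitz on each $\partial Q_i$.
\item[(c)] $f$ is the trace of some $U\in W^{1,q}(Q,\cE)$ with $\norm{DU}_{L^q}\le KL$.
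\item[(d)] $f$ has a $KL$-Lipschitz extension to $Q$.
\end{enumerate}
Each statement implies the next one. The new constants depend only on the previous ones, on $n$ and on the constant of Lipschitz $(n-2)$-connectivity.
\end{proposition}

Since the distance of $\cE$ can be rescaled, we always take $L=1$ when proving a conclusion.

We glue Lipschitz mappings as follows. Let $O_i$ be pairwise disjoint bounded open convex subsets of a closed convex set $A$, and let $\partial O_i\subseteq S_i\subseteq\overline{O_i}$. A mapping which is $K$-Lipschitz on $A\setminus\bigcup_iO_i$ and on each $S_i$ is $K$-Lipschitz on the union of these sets. To see this, cut a segment at the points where it leaves the sets $O_i$ that contain its ends.

\subsection{Extension to a Whitney skeleton}

Let $\rho:\R^n\to[0,\infty)$ be $1$-Lipschitz, with $\Omega\defeq\{\rho>0\}$ bounded. Let $\cP$ be the family of maximal closed dyadic cubes $P$ whose edge length satisfies $4\sqrt n\,\ell(P)\le\min_P\rho$. These cubes tile $\Omega$, and $\rho\le10\sqrt n\,\ell(P)$ on $P$. Let $Z$ be the union of $\R^n\setminus\Omega$ and of all their vertices. Then
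\begin{equation}\label{eq_net}
 \abs{y-x}\ge c\rho(x)\qquad\text{for distinct $x,y\in Z$}.
\end{equation}

\begin{lemma}\label{lem_skeleton}
If $\cE$ is Lipschitz $(n-2)$-connected, then every $K$-Lipschitz mapping $V:Z\to\cE$ has a $CK$-Lipschitz extension to $\R^n\setminus\bigcup_{P\in\cP}\operatorname{int}P$ such that, for each $P\in\cP$,
\begin{equation}\label{eq_skeleton}
 \Lip(V|_{\partial P})\le C\diam V(Z\cap P)/\ell(P).
\end{equation}
\end{lemma}

\begin{proof}
The faces of the cubes of $\cP$ that contain no smaller face of the same dimension form a cell decomposition of $\Omega$. Each $\partial P$ consists of a bounded number of such cells, whose edges have length comparable to $\ell(P)$. Extending $V$ successively to the cells of dimension $1,\dotsc,n-1$ gives \eqref{eq_skeleton}.

Let $x,y$ be in the domain of the extension. If $\abs{y-x}\ge\max\{\rho(x),\rho(y)\}$, we compare $x$ and $y$ with nearby points of $Z$ by \eqref{eq_skeleton}. Otherwise the segment $[x,y]$ lies in $\Omega$. It then splits into finitely many segments, each with both ends on the boundary of one cube, and \eqref{eq_skeleton} applies to each of them.
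\end{proof}

\subsection{Gain of integrability}

The first two implications are a constructive substitute for Gehring's lemma \cite{Gehring}, which avoids the use of minimizers.

\begin{proof}[Proof that \textup{(a)} implies \textup{(b)}]
We rescale $U$ to $\frac12Q$, continue it by $f(x/\abs x_\infty)$ outside $\frac12Q$, and set $g\defeq\abs{DU}\mathbf 1_{\frac12Q}$. By the maximal function theorem,
\[
 \int_1^\infty t^n\abs{\{\Max g>t\}}\frac{\dif t}t\le CK^n .
\]
Given $\varepsilon>0$, there is thus $t\in[1,e^{CK^n/\varepsilon}]$ with $t^n\abs{\{\Max g>t\}}<\varepsilon$. This superlevel set is a union of balls that meet $\frac12Q$, so it lies in $\frac34Q$ when $\varepsilon$ is small. We enlarge it to an open set $\Omega\subset\frac34Q$ that contains the non-Lebesgue points of $U$ and still satisfies $t^n\abs\Omega<\varepsilon$. By \eqref{eq_pointwise}, $U$ is $Ct$-Lipschitz on $\R^n\setminus\Omega$.

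Let $\rho\defeq\dist(\cdot,\R^n\setminus\Omega)$. For $x\in Z$, let $V(x)$ be the value of $U$ at a point of $\R^n\setminus\Omega$ nearest to $x$. By \eqref{eq_net} and Lemma~\ref{lem_skeleton}, $V$ has a $\lambda$-Lipschitz extension to the complement of the interiors of the cubes of $\cP$, with $\lambda\defeq Ct$. Since $\lambda^n\sum_P\abs P\le C^n\varepsilon$, it suffices to fix $\varepsilon$ small.
\end{proof}

\begin{proof}[Proof that \textup{(b)} implies \textup{(c)}]
We apply (b) to $f$, then after rescaling to the boundary values on each $\partial Q_i$, and so on. This produces nested generations $\mathcal G_j$ of cubes, with $\mathcal G_0=\{Q\}$, numbers $L_P\in[1,K^j]$ for $P\in\mathcal G_j$, and a mapping $U$. The mapping $U$ is $L_P$-Lipschitz on $\partial P$ and $KL_P$-Lipschitz on $\overline P$ minus the cubes of the next generation, and
\[
 \sum_{P\in\mathcal G_j}L_P^n\abs P\le2^{-j}\abs Q .
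\]
In particular $U$ is defined almost everywhere. Choose $q>n$ with $K^{q-n}<2$. The function $g(x)\defeq K\sup\{L_P\mid x\in P\}$ satisfies
\[
 \int_Qg^q\le K^q\abs Q\sum_{j\ge0}\bigl(K^{q-n}/2\bigr)^j<\infty .
\]
Let $\varphi:\cE\to\R$ be $1$-Lipschitz. In each $P\in\mathcal G_j$, replace $\varphi\circ U$ by a real-valued $L_P$-Lipschitz extension of its values on $\partial P$. We obtain Lipschitz functions $\varphi_j$ on $Q$ that equal $\varphi\circ f$ on $\partial Q$, satisfy $\abs{D\varphi_j}\le g$ almost everywhere, and converge almost everywhere to $\varphi\circ U$. Hence $U\in W^{1,q}(Q,\cE)$ has trace $f$ and $\abs{DU}\le g$.
\end{proof}

\subsection{Iteration without loss}

\begin{proof}[Proof that \textup{(c)} implies \textup{(d)}]
We work on $\Bl^n$ and prove the following claim. \emph{There is a constant $K'$ such that every $1$-Lipschitz mapping $f:\Sp^{n-1}\to\cE$ has a $K'$-Lipschitz extension to $\Bl^n\setminus\bigcup_iR_i$ which is $1$-Lipschitz on each $\partial R_i$, where the $R_i\subset\Bl^n$ are pairwise disjoint open balls of radius at most $1/2$.}

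Granting the claim, we apply it again in each $R_i$ after rescaling, and iterate. By gluing, we obtain a $K'$-Lipschitz extension of $f$ to a subset of $\Bl^n$. This subset is dense, because the balls of the $j$-th generation have radius at most $2^{-j}$. Since $\cE$ is complete, (d) follows.

To prove the claim, we rescale the mapping $U$ of (c) to $B_{1/2}$ and continue it by $f(x/\abs x)$. We take $U$ continuous and set $g\defeq\abs{DU}$. We shall fix a small $\eta>0$ and then a large $\Lambda\ge2$; the constants $C$ and $c$ depend on neither.

\emph{Step 1. Choice of a scale.} Let $\Omega\defeq\{\Max(g^q)>\Lambda^q\}$ and $\delta\defeq\dist(\cdot,\R^n\setminus\Omega)$. Since $g\le C$ outside $B_{1/2}$, for large $\Lambda$ we have $\Omega\subset B_{3/4}$ and $\abs\Omega\le C\Lambda^{-q}$. Moreover,
\begin{equation}\label{eq_average}
 \int_{B(x,t)}g^q\le C\Lambda^qt^n\qquad\text{for }t\ge\delta(x).
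\end{equation}
For $x\in\Omega$, consider the nondecreasing function of $t$
\[
 J(x,t)\defeq t^{q-n}\int_{B(x,t)}\frac{g^q+\Lambda^q}{\delta^q}.
\]
For $t\le\delta(x)/2$ it is continuous and strictly increasing, and by \eqref{eq_average}
\[
 c\Lambda^q\bigl(t/\delta(x)\bigr)^q\le J(x,t)\le C\Lambda^q\bigl(t/\delta(x)\bigr)^{q-n}.
\]
There is therefore a unique $\rho(x)\in(0,\delta(x)/2)$ with $J(x,\rho(x))=\eta^q$, and
\begin{equation}\label{eq_rho}
 c\,(\eta/\Lambda)^{\frac q{q-n}}\,\delta\le\rho\le C(\eta/\Lambda)\,\delta .
\end{equation}
We set $\rho\defeq0$ outside $\Omega$. If $\abs{y-x}<\rho(x)$, then $J(y,\rho(x)-\abs{y-x})\le\eta^q$. Hence $\rho$ is $1$-Lipschitz.

\emph{Step 2. Estimates on the cubes.} Let $\cP$ and $Z$ be associated with $\rho$. Let $a_P$ be the centre of $P\in\cP$, and set $\delta_P\defeq\delta(a_P)$ and $B^P\defeq B(a_P,\rho(a_P))\supset P$. On $B^P$ the function $\delta$ is comparable to $\delta_P$. By Morrey's inequality and the definition of $\rho$,
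\begin{equation}\label{eq_osc}
 \diam U(P)\le C\Bigl(\ell(P)^{q-n}\int_Pg^q\Bigr)^{1/q}\le C\eta\,\delta_P .
\end{equation}
A given point belongs to $B^P$ for a bounded number of cubes $P$ of each size, and by \eqref{eq_rho} for at most $C\log(\Lambda/\eta)$ sizes. Using the definition of $\rho$ again, we get
\[
 \sum_{P\in\cP}\Bigl(\frac{\delta_P}{\ell(P)}\Bigr)^q\abs P\le\frac C{\eta^q}\sum_{P\in\cP}\int_{B^P}(g^q+\Lambda^q)\le\frac C{\eta^q}\log\frac\Lambda\eta .
\]
Since $\sum_P\abs P=\abs\Omega\le C\Lambda^{-q}$, H\"older's inequality gives
\begin{equation}\label{eq_total}
 \sum_{P\in\cP}\delta_P^n\le\frac C{\eta^n}\Bigl(\log\frac\Lambda\eta\Bigr)^{n/q}\Lambda^{n-q}.
\end{equation}

\emph{Step 3. Cutting out and enlarging the holes.} By Morrey's inequality and \eqref{eq_average},
\[
 d_\cE(U(y),U(x))\le C\Lambda\max\{\abs{y-x},\delta(x)\}.
\]
In view of \eqref{eq_net} and \eqref{eq_rho}, $U|_Z$ is thus Lipschitz, with a constant controlled in terms of $\eta$ and $\Lambda$. We extend $U|_Z$ by Lemma~\ref{lem_skeleton}, and then by radial projection to each $P\setminus A_P$, where $A_P\defeq B(a_P,\ell(P)/6)$. The resulting mapping $V$ equals $f$ on $\Sp^{n-1}$ and is Lipschitz on $\Bl^n\setminus\bigcup_PA_P$, with a constant independent of $f$. By \eqref{eq_skeleton} and \eqref{eq_osc},
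\[
 \Lip(V|_{\partial A_P})\le C_0\,\eta\,\delta_P/\ell(P),
\]
where $C_0$ depends neither on $\eta$ nor on $\Lambda$.

We fix $\eta$ so that $C_0\eta\le\kappa$. Since $q>n$, by \eqref{eq_rho} and \eqref{eq_total} we can then fix $\Lambda$ so that the balls $A_P$ satisfy \eqref{eq_small}. Let $\Theta$ and $R_P$ be given by Proposition~\ref{prop_balls}. The mapping $V\circ\Theta$ is defined on $\Bl^n\setminus\bigcup_PR_P$, extends $f$, and has a Lipschitz constant independent of $f$. On $\partial R_P$, the mapping $\Theta$ is a homothety of ratio $\ell(P)/(6\kappa\delta_P)$, so $V\circ\Theta$ is $1$-Lipschitz there. The radii are at most $\kappa^2$, and the claim is proved.
\end{proof}

\section{Necessity of Lipschitz connectivity}

\subsection{Extensions with a linear estimate}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Since $k=m$ or $p<k+2$, Proposition~\ref{prop_sufficient} shows that (i) implies (ii) and (iv). Since $E_p(u)\le C\Lip(u)^p$, (ii) implies (iii).

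Assume now (iii) or (iv). Let $j\in\{0,\dotsc,k\}$, so that $j+1\le p$, and let $f:\Sp^j\to\cE$ be $L$-Lipschitz. We claim that $f$ is the trace of some $U\in W^{1,j+1}(\Bl^{j+1},\cE)$ with $\norm{DU}_{L^{j+1}}\le CL$.

Under (iii), we take $\cW=\Bl^{j+1}\times(\Sp^1)^{m-j}$ and $u(x',x'')\defeq f(x')$. Under (iv), we take $u(x',x'')\defeq f(x'/\abs{x'})$ on $\Sp^m\subset\R^{j+1}\times\R^{m-j}$, with $q=j+1$ if $j\ge1$ and $q=\min\{p,3/2\}$ if $j=0$. In the latter case $E_q(u)\le CL^q$, because $q-1<j+1$. In both cases the claim follows by restricting an extension of $u$ to a slice on which $x''$ is constant, chosen by Fubini's theorem.

For $j=0$, the claim says that any two points are joined by a curve whose length is at most a fixed multiple of their distance. Thus $\cE$ is Lipschitz $0$-connected. Applying Theorem~\ref{thm_filling} with $n=2,\dotsc,k+1$ gives (i).
\end{proof}

\subsection{Extensions without an estimate}

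The next proof is a condensation of singularities, in the spirit of Monteil \& Van Schaftingen \cite{MonteilVS}.

\begin{proof}[Proof of Theorem~\ref{thm_onto}]
Sufficiency follows from Theorem~\ref{thm_main}. Let $n\defeq\floor p\le m$ and assume that $\cE$ is not Lipschitz $(n-1)$-connected. By Theorem~\ref{thm_filling}, there are $L_j$-Lipschitz mappings $f_j:\Sp^{n-1}\to\cE$, with $L_j>0$, all of whose $W^{1,p}$ fillings satisfy $\int_{\Bl^n}\abs{DU}^p\ge2^jL_j^p$. We construct a mapping without extension in a boundary chart, identified with a part of $\R^m\times[0,\infty)$.

Write $x=(x',x'')\in\R^n\times\R^{m-n}$ and fix $e\in\Sp^{n-1}$. Take a smooth mapping $\xi:\R^m\to\R^n$ with $\xi(x)=x'$ on $B_{1/4}$ and $\xi=e$ outside $B_{1/2}$, and having $0$ as a regular value. Since $p-1<n$, the mapping $v\defeq\xi/\abs\xi$ satisfies $E_p(v)<\infty$. Shrinking the domain by a factor $r$ multiplies $E_p$ by $r^{m+1-p}$, and $0<m+1-p<m$.

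Fix $y_*\in\cE$. Using Lipschitz curves from $y_*$ to $f_j(e)$, we find small disjoint balls $D_j$ and radial Lipschitz mappings $b_j$ that equal $y_*$ outside $D_j$, equal $f_j(e)$ on $\frac12D_j$, and satisfy $E_p(b_j)\le2^{-j}$. In $\frac12D_j$ we choose finitely many disjoint balls $B(a_{ji},r_j)$ such that
\[
 \sum_ir_j^{m+1-p}L_j^p=2^{-j},
\]
and we set $u_{ji}(x)\defeq f_j(v((x-a_{ji})/r_j))$. Let $u$ equal $u_{ji}$ on $B(a_{ji},r_j)$, equal $b_j$ on the rest of $D_j$, and equal $y_*$ elsewhere. Each distance $d_\cE(u(y),u(x))$ is bounded by the sum of the corresponding distances for at most four of the mappings $b_j$ and $u_{ji}$. Hence $E_p(u)\le C\sum_j2^{-j}<\infty$.

Suppose that $U\in W^{1,p}$ has trace $u$. In coordinates centred at $a_{ji}$, consider the $n$-dimensional half-spheres $\{\abs{(x',t)}=s,\ t>0,\ x''=z\}$, with $r_j/16<s<r_j/8$ and $\abs z<r_j/8$. On almost all of them $U$ is a filling of $f_j$, and thus has energy at least $c\,r_j^{n-p}2^jL_j^p$. The energy of $U$ on the half-ball above $B(a_{ji},r_j)$ is therefore at least $c\,r_j^{m+1-p}2^jL_j^p$. The sum over $i$ and $j$ diverges, which is a contradiction.
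\end{proof}

\subsection{Traces and liftings}

\begin{proof}[Proof of Theorem~\ref{thm_dehn}]
Mappings in $W^{1,p}(\Bl^{m+1},\cN)$ have $W^{1,p}$ liftings. Since $p-1\ge1$, liftings in $W^{1-1/p,p}$ are unique up to a deck transformation \cite[th.\ 1 and lem.\ A.4]{BethuelChiron}. The two sets in the statement thus coincide if and only if every mapping in $W^{1-1/p,p}(\Sp^m,\tN)$ is a trace. By Theorem~\ref{thm_onto}, this happens if and only if $\tN$ is Lipschitz $1$-connected.

The Dehn function of $\pi_1(\cN)$ is at most quadratic if and only if every $L$-Lipschitz loop $f:\Sp^1\to\tN$ has a Lipschitz filling $V$ of area at most $CL^2$ \cite[\S1.2]{LWY}. Lipschitz $1$-connectivity clearly implies this. For the converse we check the assumption of Theorem~\ref{thm_filling}, by Morrey's conformal reparametrization.

Define $(V_1,V_2):\Bl^2\to\tN\times\R^2$ as $(V(2x),0)$ for $\abs x\le1/2$ and as $\bigl(f(x/\abs x),L(2\abs x-1)x/\abs x\bigr)$ otherwise. This mapping has area at most $CL^2$. Add a small multiple of the Euclidean metric to its pullback metric and apply the measurable Riemann mapping theorem. We obtain a quasiconformal homeomorphism $\chi$ of $\Bl^2$, fixing the three cube roots of unity, such that $(V_1,V_2)\circ\chi$ has Dirichlet energy at most $CL^2$.

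On $\Sp^1$ we can write $\chi(z)=e^{i\alpha(z)}z$ with $\abs\alpha\le2\pi/3$. The trace of $V_2\circ\chi$ is $L\chi$, so $E_2(e^{i\alpha})\le C$, and therefore $E_2(\alpha)\le C$. Extend $\alpha$ with bounded energy to $\{1\le\abs x\le2\}$, with $\alpha=0$ on the outer circle. Continuing $V_1\circ\chi$ by $f(e^{i\alpha(x)}x/\abs x)$ and rescaling, we get a filling of $f$ with energy at most $CL^2$.
\end{proof}

\section{Nonlinear estimates for compact targets}

\subsection{Lipschitz connectivity of conformal metrics}

Given a positive continuous function $w$, let $d_w(x,y)$ be the infimum of $\int_\gamma w$ over the curves $\gamma$ joining $x$ to $y$. We assume that, for some $a>m$ and $A\ge1$ and for every ball $B$,
\begin{equation}\label{eq_A1}
 \Bigl(\fint_Bw^a\Bigr)^{1/a}\le A\inf_Bw .
\end{equation}
Such metrics belong to the class studied by David \& Semmes \cite{DavidSemmes}.

\begin{proposition}\label{prop_weight}
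If $w:\R^m\to(0,\infty)$ is continuous and satisfies \eqref{eq_A1}, then $(\R^m,d_w)$ is Lipschitz $m$-connected, with a constant depending only on $m$, $a$ and $A$.
\end{proposition}

\begin{proof}
Let $h(x,r)\defeq r\inf_{B(x,r)}w$. By \eqref{eq_A1}, if $B(y,s)\subseteq B(x,r)$, then
\begin{equation}\label{eq_h}
 (s/r)\,h(x,r)\le h(y,s)\le A\,(s/r)^{1-m/a}h(x,r).
\end{equation}
We also have
\begin{equation}\label{eq_dw}
 h(x,\abs{y-x})\le d_w(x,y)\le Ch(x,\abs{y-x}),
\end{equation}
where the upper bound is Morrey's inequality for the function $d_w(x,\cdot)$. Thus $\cE\defeq(\R^m,d_w)$ is a complete length space, and in particular it is Lipschitz $0$-connected.

Let $2\le n\le m+1$ and assume that $\cE$ is Lipschitz $(n-2)$-connected. By Proposition~\ref{prop_filling}, it suffices to verify (b) or (c). After multiplying $w$ by a constant, we need only consider a $1$-Lipschitz boundary datum $f$.

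\emph{Case $n\le m$.} We verify (c) with $q=a$, using the partition of unity of \S\ref{sec_nerve} on $\Bl^n$. Let $z_i\in\Sp^{n-1}$ be a point nearest to $x_i$, and let $B^i\defeq B(f(z_i),s_i)$ be a Euclidean ball with $h(f(z_i),s_i)=\delta(x_i)$. If $i,j\in I(x)$, then $d_w(f(z_i),f(z_j))\le C\delta(x)$. By \eqref{eq_h} and \eqref{eq_dw}, it follows that $\abs{f(z_i)-f(z_j)}\le Cs_i$ and $s_j\le Cs_i$.

Let $U\defeq\sum_i\varphi_iy_i$, where the points $y_i$ are independent and uniformly distributed in $B^i$. For $i\in I(x)$ we have $U(x)\in CB^i$. Hence $d_w(U(x),f(z_i))\le C\delta(x)$, and $U$ extends $f$ continuously. The Euclidean derivative satisfies
\[
 \abs{DU(x)}\le Cs_i/\delta(x)\le C/\inf_{B^i}w .
\]
Since $\varphi_j(x)\ge c$ for some $j$, the law of $U(x)$ has density at most $C/\abs{B^i}$. By \eqref{eq_A1}, we get $\mathbb E\,(w(U(x))\abs{DU(x)})^a\le C$. For some choice of the points $y_i$ we thus have $\int_{\Bl^n}(w(U)\abs{DU})^a\le C$, which is (c).

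\emph{Case $n=m+1$.} We verify (b). Replacing $w$ by $\mu w(x_0+\mu\,\cdot)$ yields an isometric space with the same constants in \eqref{eq_A1}. We can therefore assume that $0\in f(\partial Q)$ and $h(0,1)=1$. By \eqref{eq_h} and \eqref{eq_dw}, $f$ is then $C$-Lipschitz for the Euclidean distance and takes its values in a ball $B_R$ with $R\le C$. Let $F:Q\to B_R$ be a $C$-Lipschitz extension of $f$ for that distance.

Given $s\in(0,1)$, define $G:\R^m\to\cE$ by setting $G=\id$ on $s\mathbb Z^m$ and extending successively to the faces of this grid, by Lipschitz $(m-1)$-connectivity. By \eqref{eq_h} and \eqref{eq_dw}, on each cube $P$ of the grid we have
\[
 d_w(G(y),G(x))\le C\abs{y-x}\inf_Pw .
\]
It follows that $G$ is $C$-Lipschitz from $\cE$ to $\cE$, independently of $s$. Moreover, on $B_R$ we have $d_w(G(x),x)\le Cs^{1-m/a}$, and $G\circ F:Q\to\cE$ is $Cs^{-m/a}$-Lipschitz.

Let $\varepsilon$ be the inverse of a large integer and take $s$ with $s^{1-m/a}=\varepsilon$. Set $V\defeq f$ on $\partial Q$ and $V(x)\defeq G(F(x/(1-\varepsilon)))$ on $Q'\defeq(1-\varepsilon)Q$. Then $V$ is $C$-Lipschitz on $\partial Q\cup\partial Q'$, independently of $\varepsilon$. The layer between these two boundaries consists of at most $C\varepsilon^{-m}$ cubes $Q_i$ of edge length $\varepsilon$. We extend $V$ to their faces of dimension at most $m$, so that it is $\lambda$-Lipschitz on each $\partial Q_i$, with $\lambda$ independent of $\varepsilon$. Since $\lambda^n\sum_i\abs{Q_i}\le C\varepsilon$, statement (b) holds once $\varepsilon$ is fixed small enough.
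\end{proof}

We now extend the identity of $\cM$, which plays the role of the lifting.

\begin{lemma}\label{lem_identity}
Let $m<a\le q$ and let $w:\cM\to(0,\infty)$ be continuous and satisfy \eqref{eq_A1}. There is a Lipschitz mapping $\Psi:\cM\times[0,1]\to(\cM,d_w)$ with $\Psi(\cdot,0)=\id$ and
\[
 \int_{\cM\times(0,1)}\abs{D\Psi}^{q+1}\le C\Bigl(\int_\cM w^q\Bigr)^{\frac{q+1}q}.
\]
Here $\abs{D\Psi}$ is computed for the distance $d_w$, and $C$ depends only on $\cM$, $a$, $q$ and $A$.
\end{lemma}

\begin{proof}
We normalize $\min w=1$. In a coordinate cube of fixed size, we extend $w$ to $\R^m$ by successive even reflections, which preserves \eqref{eq_A1} up to a constant. Since $w\ge1$, sets of small $d_w$-diameter have small diameter, both in $\cM$ and in $\R^m$. By Proposition~\ref{prop_weight}, there is thus a constant $c_0>0$ such that, for $j\le m$ and $L\le c_0$, every $L$-Lipschitz mapping from $\Sp^j$ to $(\cM,d_w)$ has a $CL$-Lipschitz filling.

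We perform the construction of \S\ref{sec_nerve} on $\cW=\cM\times[0,1]$ with $k=m$, taking for $y_i$ the projection of $x_i$ on $\cM$. For $t<1/2$, Morrey's inequality and \eqref{eq_A1} give
\[
 \frac{\Delta(x,t)}t\le C\Bigl(\fint_{B(x,Ct)}w^a\Bigr)^{1/a}\le C\min\bigl\{w(x),t^{-m/a}\bigr\}.
\]
If $t_1>0$ is a small constant, only fillings with $L\le c_0$ are needed to define $G$ on $\sigma(x,t)\cap\cK^{m+1}$ for $t\le t_1$. With $\psi$ from Lemma~\ref{lem_nerve}\,(b), the mapping $\Psi\defeq G\circ\psi$ satisfies $d_w(\Psi(x,t),x)\le Ct^{1-m/a}$ and $\abs{D\Psi}\le C\min\{w,t^{-m/a}\}$. Therefore
\[
 \int_{\cM\times(0,t_1)}\abs{D\Psi}^{q+1}\le C\int_\cM w^q\int_0^{t_1}t^{-m/a}\dif t\le C\int_\cM w^q .
\]
Since $w\ge1$, the conclusion follows by rescaling $t$.
\end{proof}

\subsection{Subcritical dimension}

It remains to associate a weight with a given trace. We use the height at which an extension by averaging first leaves a neighbourhood of $\cN$, as Bourgain, Brezis \& Mironescu \cite{BBM} did to estimate the degree.

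\begin{proof}[Proof of Theorem~\ref{thm_nonlinear}]
Set $q\defeq p-1>m$. Embed $\cN$ isometrically in some $\R^\nu$, and let $\Pi$ be the nearest point projection, which is smooth on the closed $\iota$-neighbourhood of $\cN$ for some $\iota>0$. Fix a small $t_0>0$. For $t\le3t_0$, let $V(x,t)\in\R^\nu$ be the average of $u$ against a standard smooth kernel on $B(x,t)$, and let
\[
 o(x,t)^p\defeq\fint_{B(x,t)}\fint_{B(x,t)}\abs{u(z)-u(y)}^p\dif z\dif y .
\]
The mapping $V$ has trace $u$, and $t\abs{DV}+\dist(V,\cN)\le Co\le C$. By the definition of $E_p$ and Fubini's theorem,
\begin{equation}\label{eq_mean}
 o(x,t)^p\le Ct^{q-m}E_p(u)\qquad\text{and}\qquad\int_0^{3t_0}\!\!\int_\cM\frac{o(x,t)^p}{t^p}\dif x\dif t\le CE_p(u).
\end{equation}
Let $\Sigma$ be the set of points $(y,t)$ with $t\le t_0$ and $\dist(V(y,t),\cN)\ge\iota$. If $E_p(u)$ is small, then $\Sigma$ is empty and $U(x,t)\defeq\Pi(V(x,t_0t))$ satisfies \eqref{eq_nonlinear}. We can thus assume that $E_p(u)\ge c$.

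Define the $1$-Lipschitz function
\[
 r(x)\defeq\min\Bigl\{t_0,\inf_{(y,t)\in\Sigma}\bigl(t+d_\cM(x,y)\bigr)\Bigr\},
\]
which is positive by \eqref{eq_mean}. If $(y,t)\in\Sigma$, then $o\ge c$ on $B(y,t)\times[2t,3t]$. Consequently,
\[
 \frac1{r(x)^q}\le C+C\int_0^{3t_0}\!\!\int_\cM\frac{o(z,\tau)^p}{(\tau+d_\cM(x,z))^q}\frac{\dif z\dif\tau}{\tau^{m+1}} .
\]
Since $q>m$, the integral in $x$ of $(\tau+d_\cM(x,z))^{-q}$ is at most $C\tau^{m-q}$. By \eqref{eq_mean}, we get $\int_\cM r^{-q}\le CE_p(u)$.

Fix $a\in(m,q)$. Let $\Max_\cM$ be the centred maximal operator on $\cM$, which preserves continuity, and let $b\ge1$ be its norm on $L^{q/a}$. Following Rubio de Francia \cite{RubioDeFrancia}, we define
\[
 w^a\defeq\sum_{j\ge0}(2b)^{-j}\,\Max_\cM^j(r^{-a}).
\]
The series converges uniformly. We have $w\ge1/r$ and $\int_\cM w^q\le CE_p(u)$. We also have $\Max_\cM(w^a)\le2b\,w^a$, so \eqref{eq_A1} holds with a constant independent of $u$.

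The mapping $v(x)\defeq\Pi(V(x,r(x)))$ has local Lipschitz constant at most $C/r\le Cw$. It is thus $C$-Lipschitz from $(\cM,d_w)$ to $\cN$. With $\Psi$ from Lemma~\ref{lem_identity}, we set
\[
 U(x,t)\defeq
 \begin{cases}
  \Pi(V(x,t))&\text{if }0<t\le r(x),\\
  v\bigl(\Psi(x,t-r(x))\bigr)&\text{if }r(x)<t<1.
 \end{cases}
\]
The two pieces agree on the graph of $r$, and $U$ has trace $u$. The energy of the first piece is at most $CE_p(u)$ by \eqref{eq_mean}. Since $r$ is $1$-Lipschitz, the energy of the second is at most $CE_p(u)^{p/(p-1)}$ by Lemma~\ref{lem_identity}.
\end{proof}

\subsection{Critical dimension}

\begin{proof}[Proof of Theorem~\ref{thm_critical}]
Assume that $\tN$ is Lipschitz $m$-connected. Since $\cM$ is simply-connected and $p-1=m\ge2$, by \cite[th.\ 1.2 and 1.8]{VS_lifting} every $u\in W^{1-1/p,p}(\cM,\cN)$ has a lifting $\widetilde u$ with
\[
 E_p(\widetilde u)\le C\bigl(E_p(u)+E_p(u)^{\frac p{p-1}}\bigr).
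\]
We apply Theorem~\ref{thm_main} on $\cM\times[0,1]$, with the datum $\widetilde u$ at both ends, and compose with $\pi$.

Conversely, assume \eqref{eq_nonlinear}. We check the assumption of Theorem~\ref{thm_filling} with $n=m+1$. Let $f:\Sp^m\to\tN$ be $L$-Lipschitz. If $L$ is small, then $f$ can be filled in a geodesic ball, so we assume that $L\ge c$. Fix a smooth mapping $v:\R^m\to\Sp^m$ of degree one, equal to a point $e$ outside $B_1$. In a chart of $\cM$, set $u_\varepsilon(x)\defeq\pi(f(v(x/\varepsilon)))$, and extend $u_\varepsilon$ by a constant. As $\cN$ is bounded, we have $d_\cN(u_\varepsilon(y),u_\varepsilon(x))\le C\min\{1,L\abs{y-x}/\varepsilon\}$, and hence $E_p(u_\varepsilon)\le CL^m$ uniformly in $\varepsilon$.

By \eqref{eq_nonlinear}, $u_\varepsilon$ has an extension with energy at most $CL^{m+1}$. We lift it on a half-ball of fixed radius $r_0$ to a mapping $\widetilde U$. By uniqueness of liftings, we can assume that $\widetilde U$ has trace $f(v(\cdot/\varepsilon))$ on the flat boundary. For some $s\in(\varepsilon,r_0)$, on the half-sphere $S_s^+$ of radius $s$,
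\[
 s\int_{S_s^+}\abs{D\widetilde U}^{m+1}\le\frac{CL^{m+1}}{\log(r_0/\varepsilon)} .
\]
For small $\varepsilon$, Morrey's inequality shows that $\widetilde U|_{S_s^+}$ stays in a small ball around its boundary value $f(e)$. We keep $\widetilde U$ inside $S_s^+$, interpolate geodesically to $f(e)$ between $S_s^+$ and $S_{2s}^+$, and continue by $f(e)$. This gives a mapping on the half-space with trace $f(v(\cdot/\varepsilon))$ and energy at most $CL^{m+1}$.

By conformal invariance, we obtain a filling of $f\circ v'$ on $\Bl^{m+1}$ with the same energy, where $v':\Sp^m\to\Sp^m$ is a fixed smooth mapping of degree one. Attaching on an annulus the composition of $f$ with a fixed smooth homotopy from $v'$ to the identity yields a filling of $f$ with energy at most $CL^{m+1}$.
\end{proof}

\end{document}
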